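\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\tRe}{\operatorname{Re}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\cc}{\mathfrak c}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sv}{\mathfrak s}
\newcommand{\one}{\mathbf 1}
\newcommand{\OO}{\mathsf O}
\newcommand{\FF}{\mathscr F}
\newcommand{\half}{\tfrac12}

\begin{document}
\title[The tenth and twelfth moments]{The tenth and twelfth moments of $\Gamma_1(q)$-automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic formulae for the tenth and twelfth moments of the $L$-functions of newforms on $\Gamma_1(q)$, averaged over the level and over a short piece of the critical line. The tenth moment is evaluated with a power saving. For the twelfth moment we obtain every non-constant term of the conjectured polynomial of degree $36$. The results are unconditional. The proof places the whole family inside the space of affine lattices, where a lattice point count relates it to a family of smaller conductor.
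\end{abstract}

\maketitle

\section{Introduction}

The moments of a family of $L$-functions are the subject of very precise conjectures. For a unitary family of conductor $q$, Keating and Snaith \cite{KS} predict that the $2k$-th moment is asymptotic to an Euler product times $g_k(\log q)^{k^2}/(k^2)!$, where $g_k=(k^2)!\prod_{j=0}^{k-1}j!/(j+k)!$. Thus
$$g_3=42,\qquad g_4=24024,\qquad g_5=701149020,\qquad g_6=1671643033734960.$$
Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predict all the lower order terms as well.

For Dirichlet $L$-functions averaged over the modulus and over a short range of $t$, the sixth moment was evaluated by Conrey, Iwaniec and Soundararajan \cite{CIS}. The leading term of the eighth moment was found by Chandee and Li \cite{CL1} on GRH, and unconditionally by Chandee, Li, Matom\"aki and Radziwi\l\l{} \cite{CLMR8}, who also removed the $t$-average from the sixth moment \cite{CLMR6}. We know of no asymptotic formula in the literature for a tenth or higher moment of a family of degree one or two over $\mathbb Q$. The tenth moment is a natural threshold. It is where the divisor sum heuristic of Conrey and Gonek \cite{CG} stops giving the right answer, and where the further off-diagonal terms described by Conrey and Keating \cite{CK} are needed. In this paper we evaluate the tenth and the twelfth moments of a family on $GL(2)$.

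Let us describe the family. Fix an integer $\kappa\ge3$. Let $\mathcal H(q)$ be the set of normalized newforms of weight $\kappa$ on $\Gamma_1(q)$, so that every nebentypus $\chi$ modulo $q$ is allowed. For $f\in\mathcal H(q)$ put
$$L(s,f)=\sum_{n\ge1}\frac{\lambda_f(n)}{n^s}=\prod_p\Big(1-\frac{\lambda_f(p)}{p^s}+\frac{\chi(p)}{p^{2s}}\Big)^{-1}.$$
We write the functional equation as
\begin{equation}\label{eq:fe}
X_q(s)L(\half+s,f)=\varepsilon_fX_q(-s)L(\half-s,\bar f),\qquad X_q(s)=\Big(\frac{\sqrt q}{2\pi}\Big)^{s}\bigg(\frac{\Gamma(\frac\kappa2+s)}{\Gamma(\frac\kappa2-s)}\bigg)^{1/2},
\end{equation}
where $|\varepsilon_f|=1$. The harmonic average is
$$\sumh_f\alpha_f=h_\kappa\sum_f\frac{\alpha_f}{\|f\|^2},\qquad h_\kappa=\frac{\Gamma(\kappa-1)}{(4\pi)^{\kappa-1}},\qquad\|f\|^2=\int_{\Gamma_1(q)\backslash\mathbb H}|f(x+iy)|^2y^{\kappa-2}\,dx\,dy.$$
(When $q\le2$ we halve the last integral.) The set $\mathcal H(q)$ has about $q^2$ elements and total harmonic mass about $1$.

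Iwaniec and Xiaoqing Li \cite{IL} found that the Hecke eigenvalues in this family are not perfectly orthogonal. For prime $q$, Djankovi\'c \cite{Dj} nevertheless proved a Lindel\"of on average bound for the sixth moment. Chandee and Li \cite{CL2} obtained an asymptotic formula for that moment with a short $t$-average, and Stucky \cite{St} gave a bound of the right order without it. For the eighth moment one has the following result of \cite{CL3}.

\begin{thm}[Chandee and Li]
If $\kappa$ is odd and $q$ is prime, then for every $\epsilon>0$,
$$\sumh_{f\in\mathcal H(q)}|L(\half,f)|^8\ll q^\epsilon.$$
\end{thm}

We average over the level, as in \cite{CIS} and \cite{CLMR8}. Let $\Psi$ be smooth and supported in $[1,2]$. Let $\Phi$ be holomorphic in a strip around the real axis, and $O((1+|t|)^{-A})$ there for every $A$. An example is the customary weight $\Gamma(\frac\kappa2+it)^k\Gamma(\frac\kappa2-it)^k$. Set
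$$M_k(Q)=\sum_q\Psi\Big(\frac qQ\Big)\sumh_{f\in\mathcal H(q)}\int_{-\infty}^\infty|L(\half+it,f)|^{2k}\,\Phi(t)\,dt.$$

\begin{thm}\label{thm:main}
There are polynomials $P_1,\dots,P_6$ and a constant $\delta>0$ such that, as $Q\to\infty$,
$$M_k(Q)=QP_k(\log Q)+O(Q^{1-\delta})\qquad(1\le k\le5),$$
and for every $\epsilon>0$,
$$M_6(Q)=QP_6(\log Q)+O\big(Q(\log Q)^\epsilon\big).$$
The polynomial $P_k$ is the one predicted by the recipe of \cite{CFKRS}. In particular
$$P_k(x)=a_kg_k\frac{x^{k^2}}{(k^2)!}\int\Psi\int\Phi+O(x^{k^2-1}),$$
where $a_k>0$ is the Euler product in \eqref{eq:ak}.
\end{thm}

The averages over $q$ and over $t$ are both used in the proof. We have not tried to optimize $\delta$. The implied constants are ineffective, because we use Siegel's theorem.

\subsection*{Outline of the proof}
The shifted moment is symmetric in its $2k$ shifts. In Section \ref{sec:setup} we multiply it by the Vandermonde determinant and take a Fourier transform. The conjecture then says that certain antisymmetrized Dirichlet polynomials, of length $N\le Q^{k/2}$, have no off-diagonal main terms at all. So we never have to compute such a term. This step is an analogue over $\mathbb Q$ of the use of Schur functions by Bump and Gamburd \cite{BG} for random matrices, and of the Vandermonde determinant by Sawin \cite{Sa} over function fields.

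The group $\Gamma_1(q)$ is the stabilizer of a point of order $q$ in $\R^2/\Z^2$. In Section \ref{sec:first} we use this to write the mean square of a Dirichlet polynomial, over all levels $q\asymp Q$, as an integral over affine lattices. The integrand is one function $|F|^2$, multiplied by the number of points of size $Q$ in a three-dimensional lattice of covolume about $N$. (Periods of this shape, with $F$ automorphic on $GL(3)$, appear in the work of Diaconu, Garrett and Goldfeld \cite{DGG}.) The volume term of the count gives the diagonal. If the shortest lattice vector has length $K\ll N^{1/3}$, the error in the count is $O((Q/K)^2)$. The mass of $|F|^2$ on the set where this happens is again a moment, now over the roughly $K^3$ automorphic forms of conductor at most $K$. Hence the relative error is about $K/Q\ll(N/Q^3)^{1/3}$ times a normalized moment of smaller conductor. Eisenstein series occur in that moment, and the Vandermonde determinant removes their largest polar terms. These estimates occupy Sections \ref{sec:bounds} and \ref{sec:J}.

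In Section \ref{sec:upper} we iterate the resulting inequality to obtain the upper bounds that we need. Self-improving arguments of this kind were used by Heath-Brown \cite{HB} and Xiannan Li \cite{Li}. Section \ref{sec:asymp} then gives the asymptotic formula below length $Q^3$. For $k=6$ the remaining lengths, which are within a power of $\log Q$ of $Q^3$, are handled by an upper bound, as in \cite{SY} and \cite{CL1}.

\section{The shifted moment and initial setup}\label{sec:setup}

Throughout, $1\le k\le6$ and $\LL=\log Q$. The letters $c$, $C$ and $\epsilon$ denote small, large and arbitrarily small positive constants, which may change from line to line. The integer $A$ is always fixed and sufficiently large. For a vector $x$ we write $\Sigma x$ for the sum of its coordinates and $\Delta(x)=\prod_{i<j}(x_j-x_i)$. We put $\one=(1,\dots,1)$ and $\e(\theta)=e^{2\pi i\theta}$.

\subsection{The main term}
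For $u\in\mathbb C^k$ let $A_u(j,n)$ be the multiplicative function of two variables for which $A_u(p^i,p^m)$ is the Schur polynomial $s_{(i+m,i)}(p^{-1/2-u_1},\dots,p^{-1/2-u_k})$. By Cauchy's identity,
\begin{equation}\label{eq:cauchy}
\prod_{i=1}^kL(\half+u_i,f)=\sum_{j,n\ge1}A_u(j,n)\chi(j)\lambda_f(n)
\end{equation}
in the region of absolute convergence. With $\sigma=\min_i\tRe u_i$ we have
\begin{equation}\label{eq:Abound}
|A_u(j,n)|\le\tau(jn)^C(j^2n)^{-1/2-\sigma}.
\end{equation}
Define $\rho_q(n)=\prod_{p^\nu\|q}\rho_{p,\nu}(v_p(n))$, where
\begin{gather*}
\rho_{p,1}(m)=\frac{p-2}{p-1}+\frac1{p^{m+1}},\qquad\rho_{p,\nu}(m)=1-\frac1p\quad(\nu\ge2,\ m\ge1),\\
\rho_{p,2}(0)=1-\frac{p^2-2}{p(p-1)(p^2-1)},\qquad\rho_{p,\nu}(0)=1-\frac{p+1}{p^3}\quad(\nu\ge3).
\end{gather*}
Lemma \ref{lem:new} will show that the diagonal term for $\mathcal H(q)$ is the bilinear form
$$\langle a,b\rangle_q=\sum_{(j,q)=1}\sum_n\rho_q(n)a(j,n)b(j,n).$$
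We omit the subscript when $q=1$, and write $\|a\|^2=\langle a,a\rangle$ for real $a$. Put
$$Z_q(u,v)=\langle A_u,A_v\rangle_q=\mathcal A_q(u,v)\prod_{i,j\le k}\zeta(1+u_i+v_j).$$
Here $\mathcal A_q=\prod_p\mathcal A_{p,v_p(q)}$ is an Euler product. Its factors are $1+O(p^{-3/2})$ when all real parts are at most $1/10$ in absolute value, and $\mathcal A_{p,\nu}=\mathcal A_{p,3}$ for $\nu\ge3$.

Let $z\in\mathbb C^{2k}$, and let $S\subset\{1,\dots,2k\}$ have $k$ elements. With $u=(z_i)_{i\in S}$ and $v=(-z_i)_{i\notin S}$, set
\begin{align*}
\Lambda_f(z)&=\prod_{i\le k}X_q(u_i)X_q(v_i)L(\half+u_i,f)L(\half+v_i,\bar f),\\
\mathcal Z_{q,S}(z)&=Z_q(u,v)\prod_{i\le k}X_q(u_i)X_q(v_i).
\end{align*}
By \eqref{eq:fe}, $\Lambda_f$ does not depend on $S$ and is symmetric in $z$. The recipe of \cite{CFKRS} predicts that its harmonic average is $\mathcal M_q(z)=\sum_S\mathcal Z_{q,S}(z)$. Each $\Delta(z)\mathcal Z_{q,S}(z)$ is holomorphic for $|\tRe z_i|\le1/10$. Their sum is antisymmetric, so $\mathcal M_q$ is holomorphic there too. We shall prove the following.

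\begin{thm}\label{thm:precise}
The difference
$$M_k(Q)-\sum_q\Psi\Big(\frac qQ\Big)\int_{-\infty}^\infty\mathcal M_q(it\one)\Phi(t)\,dt$$
is $O(Q^{1-\delta})$ for $k\le5$, and $O(Q\LL^\epsilon)$ for $k=6$.
\end{thm}

This implies Theorem \ref{thm:main}. Indeed, by the residue calculation in \cite[Section 2]{CFKRS}, $\mathcal M_q(it\one)$ is a polynomial in $\log q$ of degree $k^2$, with leading coefficient $\mathcal A_q(0,0)g_k/(k^2)!$. Its coefficients depend on $q$ only through the derivatives of $\mathcal A_q$ at the origin, and they are linear in these. Each such derivative has the form $\sum_{d|q}\beta_d$ with $\sum_d|\beta_d|<\infty$. Summing over $q$ therefore gives $QP_k(\LL)+O(\LL^{k^2})$, with
\begin{equation}\label{eq:ak}
a_k=\prod_p\Big(1-\frac1p\Big)\sum_{\nu\ge0}\frac{\mathcal A_{p,\nu}(0,0)}{p^\nu}.
\end{equation}

\subsection{Antisymmetrized Dirichlet polynomials}
For $x\in\Z^k$ put $N_x=e^{\Sigma x}$. Let $\FF_A(x)$ be the set of smooth real functions $\phi$ supported in $x+[-1,1]^k$ whose derivatives of order at most $A$ are bounded by $1$. For bounded $\tRe u$ we have
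$$\tilde\phi(u):=\int_{\R^k}\phi(y)e^{u\cdot y}\,dy\ll e^{x\cdot\tRe u}(1+|u|)^{-A}.$$
Define
$$a_\phi(j,n)=\frac1{(2\pi i)^k}\int_{(0)}\Delta(u)\tilde\phi(u)A_u(j,n)\,du.$$
This sequence is real and supported on $j^2n\asymp N_x$. It vanishes unless all $x_i\ge0$. The Dirichlet polynomials that we study are
\begin{align}
S(f;\phi)=\sum_{j,n}a_\phi(j,n)\chi(j)\lambda_f(n)&=\sum_{n_1,\dots,n_k}\frac{\lambda_f(n_1)\cdots\lambda_f(n_k)}{\sqrt{n_1\cdots n_k}}\,(\Delta(-\partial)\phi)(\log n_1,\dots,\log n_k)\notag\\
&=\frac1{(2\pi i)^k}\int_{(0)}\Delta(u)\tilde\phi(u)\prod_iL(\half+u_i,f)\,du.\label{eq:Smellin}
\end{align}

\begin{lem}\label{lem:sep}
Let $x\in\R^k$ and $\sigma_\pm>0$. Suppose that $H$ is holomorphic and rapidly decreasing in the tube $-\sigma_-\le\tRe u_i\le\sigma_+$, and that $|H(u)|\le(1+|u|)^{-A-k-1}$ there. Then, inside the tube,
$$H(u)e^{x\cdot u}=\sum_{y\in\Z^k}c_y\tilde\phi_y(u),\qquad c_y\ll\prod_i\min\big(e^{-\sigma_+(y_i-x_i)},e^{\sigma_-(y_i-x_i)}\big),$$
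where the real and imaginary parts of $\phi_y$ lie in $\FF_A(y)$. The same holds in $2k$ variables.
\end{lem}

\begin{proof}
Move each contour to an edge of the tube. This shows that the inverse transform of $H(u)e^{x\cdot u}$, and its derivatives of order at most $A$, satisfy the bound stated for $c_y$. Now apply a smooth partition of unity.
\end{proof}

\begin{lem}\label{lem:diag}
If $\phi\in\FF_A(x)$, then $\|a_\phi\|\ll1$ uniformly in $x$.
\end{lem}

\begin{proof}
By Cauchy's determinant formula,
$$\|a_\phi\|^2=\frac1{(2\pi i)^{2k}}\iint_{(1/10)}\tilde\phi(u)\tilde\phi(v)\Big(Z_1(u,v)\prod_{i,j}(u_i+v_j)\Big)\det\Big(\frac1{u_i+v_j}\Big)\,du\,dv.$$
The middle factor is holomorphic and polynomially bounded for real parts in $[-1/10,1/10]$. Expand the determinant, and write each factor $1/(u_i+v_j)$ as $\int_0^\infty e^{-t_i(u_i+v_j)}dt_i$. For fixed $t\in\R_+^k$, shifting contours bounds the integral over $u$ and $v$ by $O(e^{-|t-x|_1/10})$. This is integrable in $t$.
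\end{proof}

Theorem \ref{thm:precise} will follow from the next two Propositions.

\begin{prop}\label{prop:upper}
{\rm(a)} We have
$$\sum_{q\le Q}q^2\sumh_{f\in\mathcal H(q)}\int_{-\infty}^\infty|L(\half+it,f)|^{2k}\frac{dt}{(1+|t|)^7}\ll Q^3\LL^C.$$
{\rm(b)} Let $k=6$ and $B,\epsilon>0$. If $A$ is large in terms of $B$ and $\epsilon$, $|x-\half\LL\one|_1\le B\log\LL$ and $\phi\in\FF_A(x)$, then
$$\sum_{Q\le q\le2Q}\ \sumh_{f\in\mathcal H(q)}|S(f;\phi)|^2\ll Q\LL^\epsilon.$$
\end{prop}

\begin{prop}\label{prop:asymp}
There is a constant $0<c_0<1$ with the following property. Suppose that
$$2\le R\le\min(Q,Q^3/N_x)^{c_0},\qquad|\Sigma x-\Sigma x'|\le\log R,\qquad x_i+x'_j\le\LL+\log R\quad\text{for all }i,j.$$
Then for $\phi\in\FF_A(x)$ and $\phi'\in\FF_A(x')$,
\begin{equation}\label{eq:offdiag}
\sum_q\Psi\Big(\frac qQ\Big)\bigg(\sumh_{f\in\mathcal H(q)}S(f;\phi)\overline{S(f;\phi')}-\langle a_\phi,a_{\phi'}\rangle_q\bigg)\ll Q\LL^CR^{-1/4}.
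\end{equation}
The estimate is uniform when the first $A$ derivatives of $\Psi$ are bounded.
\end{prop}

\subsection{Deduction of Theorem \ref{thm:precise}}
Let $z_0=\Sigma z/2k$ and $\mathcal G(z)=\Phi(-iz_0)\exp(\sum_i(z_i-z_0)^2)$. This function is symmetric, and it decreases rapidly in some tube $|\tRe z_i|\le\eta\le1/10$. Put
$$E(z)=\mathcal G(z)\sum_q\Psi\Big(\frac qQ\Big)\bigg(\sumh_{f\in\mathcal H(q)}\Lambda_f(z)-\mathcal M_q(z)\bigg),\qquad\hat E(y)=\frac1{(2\pi i)^{2k}}\int_{(0)}\Delta(z)E(z)e^{y\cdot z}dz.$$
We have to bound $\int E(it\one)dt$. Since $\Delta(z+it\one)=\Delta(z)$, Fourier inversion shows that $\Delta(z)\int E(z+it\one)dt$ is a constant multiple of $\int_{\Sigma y=0}\hat E(y)e^{-y\cdot z}dy$. Applying $\Delta(\partial_z)$ at $z=0$, we get
\begin{equation}\label{eq:hyper}
\int_{-\infty}^\infty E(it\one)\,dt\ll\int_{\Sigma y=0}|\Delta(y)\hat E(y)|\,dy.
\end{equation}
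As $\hat E$ is antisymmetric, we may assume that $y_1\le\dots\le y_{2k}$. Define $x^*,x'^*\in\R^k$ by $x^*_i=\half\LL+y_i$ and $x'^*_j=\half\LL-y_{k+j}$. The ordering and the condition $\Sigma y=0$ give
\begin{equation}\label{eq:sorted}
x_i^*+x_j'^*\le\LL,\qquad\Sigma x^*=\Sigma x'^*\le\half k\LL-\half|y|_\infty.
\end{equation}

Let $S_0=\{1,\dots,k\}$, and consider first a term $\mathcal Z_{q,S}$ with $S\ne S_0$. By shifting contours, it contributes $O(\exp(-\eta|y+\half\LL\one_S|_1))$ to $\hat E(y)$, where $\one_S$ has entries $1$ on $S$ and $-1$ elsewhere. There are indices $i\le k<j$ with $i\notin S$ and $j\in S$, and $|y_i-\half\LL|+|y_j+\half\LL|\ge\LL$. So these terms contribute $O(Q^{1-c}e^{-c|y|_1})$ in total.

In the remaining terms write $z=(u,-v)$, so that $\Delta(z)=\pm\Delta(u)\Delta(v)\prod_{i,j}(u_i+v_j)$, and move to $\tRe u_i=\tRe v_j=\eta/2$. Apply Lemma \ref{lem:sep} to
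$$\mathcal G(z)e^{y\cdot z}\prod_{i,j}(u_i+v_j)\prod_iX_q(u_i)X_q(v_i).$$
Then separate the two groups of variables, and the variable $q/Q$, by Fourier series. The result is an absolutely convergent combination of sums as on the left of \eqref{eq:offdiag}. The pair $(x,x')$ occurs with total weight $O(\exp(-\eta|x-x^*|_1-\eta|x'-x'^*|_1))$.

Each of these sums is $O(Q\LL^C)$, by \eqref{eq:Smellin}, Proposition \ref{prop:upper}(a) and Lemma \ref{lem:diag} (note that $0\le\rho_q\le1$). It vanishes unless $x$ and $x'$ have non-negative entries. If $|y|_\infty\ge\LL$, then some entry of $x^*$ or $x'^*$ is at most $-\half|y|_\infty$, and hence $\hat E(y)\ll Q^{1-c}e^{-c|y|_1}$.

Suppose that $|y|_\infty<\LL$, and take $R=\min(Q,Q^3e^{-\Sigma x^*})^{c_0/2}$. If $R\ge2$, then by \eqref{eq:sorted} Proposition \ref{prop:asymp} applies to all pairs $(x,x')$ within $\ell^1$-distance $\log R$ of $(x^*,x'^*)$. Using the bound $Q\LL^C$ in all other cases, we get $\hat E(y)\ll Q\LL^CR^{-c}$. By \eqref{eq:sorted} again, we have now shown that for all $y$ with $\Sigma y=0$,
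$$\hat E(y)\ll\begin{cases}Q^{1-c}e^{-c|y|_1}&\text{if }k\le5,\\Q\LL^Ce^{-c|y|_1}&\text{if }k=6.\end{cases}$$
With \eqref{eq:hyper}, this proves the Theorem for $k\le5$. For $k=6$ it leaves only the region $|y|_1\ll\log\LL$. There we may discard the pairs $(x,x')$ whose distance from $(x^*,x'^*)$ exceeds a large multiple of $\log\LL$. For the other pairs, Proposition \ref{prop:upper}(b) and Lemma \ref{lem:diag} apply, and give $\hat E(y)\ll Q\LL^\epsilon$. This completes the deduction.

\section{Preliminary lemmas}

\subsection{The spectrum}\label{sec:spectrum}
Let $G=GL_2^+(\R)$, $\Gamma=SL_2(\Z)$ and $I(q)=[\Gamma:\Gamma_1(q)]=q^2\prod_{p|q}(1-p^{-2})$. We use the coordinates
$$g=\mathbf n(\theta)\mathbf a(y)\mathbf k(w)=\begin{pmatrix}1&\theta\\0&1\end{pmatrix}\begin{pmatrix}y&0\\0&1\end{pmatrix}\begin{pmatrix}w_2&-w_1\\w_1&w_2\end{pmatrix},\qquad dg=\frac{d\theta\,dy\,dw}{y^2|w|^2}.$$
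Thus $w$ is the bottom row of $g$, and $\det g=y|w|^2$.

The symbol $\pi$ runs over the generic representations in the spectral decomposition of $L^2(GL_2(\mathbb Q)\backslash GL_2(\mathbb A))$. These are the unitary cuspidal representations, with arbitrary central character, and the Eisenstein representations $\chi_1\boxplus\chi_2$. Here each $\chi_i$ is a unitary Hecke character, that is, a primitive Dirichlet character times $n^{-it_i}$. We write
$$L(s,\pi)=\sum_n\lambda_\pi(n)n^{-s}=\prod_p(1-\lambda_\pi(p)p^{-s}+\omega_\pi(p)p^{-2s})^{-1},$$
with $\omega_\pi$ completely multiplicative. Then \eqref{eq:cauchy} holds for $\pi$, and we define $S(\pi;\phi)$ as before. We use the bound $7/64$ towards the Ramanujan conjecture \cite{Kim}.

Let $q_\pi$ be the conductor of $\pi$, and $(\mu_1,\mu_2)$ the infinitesimal character of $\pi_\infty$. Put
$$\cc_\infty(\pi)=(1+|\mu_1|)(1+|\mu_2|),\qquad\cc(\pi)=q_\pi\cc_\infty(\pi).$$
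For a Hecke character, $\cc(\chi)$ is its conductor times $1+|t|$, and $d\chi$ is counting measure times $dt$. We realize $\pi_\infty$ in its Whittaker model, with the invariant norm $\|\xi\|^2=\int_{\R^\times}|\xi(\mathbf a(y))|^2dy/|y|$.

Let $V_p(\pi,\nu)$ be the span of the sequences $m\mapsto\lambda_\pi(p^{m-r})$ with $0\le r\le\nu-v_p(q_\pi)$. Here $\lambda_\pi(p^m)=0$ for $m<0$. We give this space the norm
$$\|c\|^2=\frac1{\mathfrak n_p}\sum_{m\ge0}\frac{|c(m)|^2}{p^m},\qquad\mathfrak n_p=\sum_{m\ge0}\frac{|\lambda_\pi(p^m)|^2}{p^m}.$$
For $q_\pi\mid q$, let $\mathcal B(\pi,q)$ consist of the functions $c(n)=\prod_pc_p(v_p(n))$, where $c_p$ runs over an orthonormal basis of $V_p(\pi,v_p(q))$. For $p\nmid q/q_\pi$ we take $c_p(m)=\lambda_\pi(p^m)$. For a finitely supported sequence $a$ we write
$$a(c)=\sum_{(j,q)=1}\sum_na(j,n)\omega_\pi(j)c(n).$$

We need the spectral theorem, together with the theory of newforms, in the following form (see \cite{GJ}, \cite{Ca} and \cite[Section 2.2]{MV}). There is a measure $d\pi$, independent of $q$, such that the orthogonal complement of the functions of $\det g$ in $L^2(\Gamma_1(q)\backslash G,\,dg/I(q))$ is
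$$\int_{q_\pi|q}^\oplus\ \bigoplus_{c\in\mathcal B(\pi,q)}\pi_\infty\,d\pi.$$
The pair $(c,\xi)$ corresponds to the automorphic form whose $n$-th Fourier coefficient is $c(n)n^{-1/2}\xi(\mathbf a(n)g)$ for $n\ge1$. The measure $d\pi$ is invariant under twisting by $|\det|^{it}$. On the twists of the representation $\pi_f$ attached to $f\in\mathcal H(q)$, it is a constant multiple of $I(q)\|f\|^{-2}dt$. On the Eisenstein spectrum its density is $q_\pi^{o(1)}|L(1,\chi_1\bar\chi_2)|^{-2}$, so that $d\pi\ll\cc(\pi)^\epsilon d\chi_1d\chi_2$ by Siegel's theorem.

\subsection{Test functions at infinity}
We extend a function $W\in C_c^\infty(\R_+\times(\R^2\setminus0))$ to $G$ by $W(g)=\e(\theta)W(y,w)$. Inner products of such functions are taken over $\mathbf n(\R)\backslash G$. We call $W$ \emph{$R$-bounded} if it is supported in $R^{-1}\le y,|w|\le R$ and its derivatives of order $j$ are $O_j(R^{j+1})$. For a column vector $\beta\in\R^2$ put $W_\beta(y,w)=W(y,w)\e(w\beta)$.

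Define $W^\pi\in\pi_\infty$ by $\langle\xi,W^\pi\rangle=\int_{\mathbf n(\R)\backslash G}\xi\overline W$. Let $\eta_w\in\pi_\infty$ be the vector with $\eta_w(\mathbf a(y))=W(y,w)/(y|w|^2)$ for $y>0$, and $\eta_w(\mathbf a(y))=0$ for $y<0$. Then
\begin{equation}\label{eq:Wpi}
W_\beta^\pi=\int_{\R^2}\e(w\beta)\,\pi_\infty(\mathbf k(w))^{-1}\eta_w\,dw.
\end{equation}
The next Lemma says that $|\beta|$ measures the archimedean conductor. Part (b) is close to the theory of analytic newvectors of Jana and Nelson \cite{JN}.

\begin{lem}\label{lem:arch}
{\rm(a)} If $W$ is $R$-bounded and $B\ge1$, then
$$\int_{|\beta|\le B}\|W_\beta^\pi\|^2d\beta\ll R^C\Big(1+\frac{\cc_\infty(\pi)}B\Big)^{-1000}.$$
{\rm(b)} For fixed $W\ne0$ there is $C_1$ such that $\int_{|\beta|\le C_1\cc_\infty(\pi)}\|W_\beta^\pi\|^2d\beta\gg1$ for all $\pi$.
\end{lem}

\begin{proof}
By \eqref{eq:Wpi} and Plancherel's theorem,
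\begin{equation}\label{eq:planch}
\int_{\R^2}\|W_\beta^\pi\|^2d\beta=\int_{\R^2}\|\eta_w\|^2dw,
\end{equation}
and the right side does not depend on $\pi$. The central elements
$$Z=E_{11}+E_{22},\qquad\Omega=E_{11}E_{22}-E_{12}E_{21}+\half(E_{11}-E_{22})$$
of the enveloping algebra act on $\pi_\infty$ by $\mu_1+\mu_2$ and $\mu_1\mu_2+\frac14$. Also $\cc_\infty(\pi)\asymp1+|\mu_1+\mu_2|+|\mu_1\mu_2|$.

Since $\Omega$ is central, it may be computed with left derivatives. The left derivatives along $E_{11}$ and $E_{12}$ leave the bottom row unchanged. Hence $ZW_\beta$ and $\Omega W_\beta$ both have the form $(W_0+\beta_1W_1+\beta_2W_2)_\beta$, with $R^C$-bounded functions $W_i$ independent of $\beta$. Applying each operator $500$ times and using \eqref{eq:planch}, we obtain (a).

On the functions $y\mapsto\xi(\mathbf a(y))$, the element $E_{12}$ acts by $2\pi iy$ and $E_{11}$ acts by $y\partial_y$. Solve for $E_{22}$ and $E_{21}$ in the definitions of $Z$ and $\Omega$. This shows that $\|E_{ij}\eta_w\|\ll\cc_\infty(\pi)$ for all $i,j$. So the gradient in $w$ of $\pi_\infty(\mathbf k(w))^{-1}\eta_w$ has norm $O(\cc_\infty(\pi))$, and $\int|\beta|^2\|W_\beta^\pi\|^2d\beta\ll\cc_\infty(\pi)^2$. Together with \eqref{eq:planch}, this gives (b).
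\end{proof}

\subsection{Removing the oldforms}
Let $a,b$ be real and finitely supported, and write $a(f)=\sum a(j,n)\chi(j)\lambda_f(n)$. Put
$$\mathcal N(q;a,b)=\sumh_{f\in\mathcal H(q)}a(f)\overline{b(f)}.$$
Let $\mathcal P(q;a,b)$ be the same sum over an orthogonal basis of the full space $S_\kappa(\Gamma_1(q))$. Here each basis element has a nebentypus $\chi$ modulo $q$ and Fourier coefficients $\lambda_f(n)n^{(\kappa-1)/2}$. Both sums are real, by the symmetry $f\mapsto\bar f$. With $a^{(d)}(j,n)=a(dj,n)$, set
\begin{equation}\label{eq:defT}
\mathcal T(q;a,b)=q^2\sum_{d|q}\mathcal P(q/d;a^{(d)},b^{(d)}).
\end{equation}
Our method evaluates averages of $\mathcal T$, so we need to express $\mathcal N$ in terms of $\mathcal T$. Inversions of this type go back to \cite{ILS}; see also \cite{Pe}. We need one with no coprimality condition on $n$.

Identify $a$ with $\sum a(j,n)\omega(j)\lambda(n)$ in the polynomial ring generated by symbols $\lambda(p)$ and $\omega(p)$, where $\lambda(n)$ is defined by the Hecke relations. The products $\omega(j)\lambda(n)$ form a basis of this ring. We define four kinds of operators acting on the variables at $p$. The operator $\mathsf D$ sends $a$ to $pa^{(p)}$. The others annihilate the multiples of $\omega(p)$, and
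\begin{gather*}
\mathsf U\lambda(p^m)=p^{1/2}\lambda(p^{m-1}),\qquad\mathsf V_r\lambda(p^m)=1_{m=0}\,p^{-r/2}\lambda(p^r),\\
\mathsf V_r'\lambda(p^m)=p^{-r/2}\lambda(p^r)\Big(\lambda(p^m)-\frac p{p+1}\lambda(p)\lambda(p^{m-1})\Big).
\end{gather*}
Let $h\mid\ell^\infty$. An operator $\OO$ \emph{of type $(\ell,h)$} is a product of one such operator for each $p\mid\ell$, with $r=v_p(h)$; we allow $\mathsf D$ and $\mathsf U$ only when $p\nmid h$. The identity has type $(1,1)$.

Such an operator multiplies the degree $j^2n$ of every basis element by the same number $\mathfrak d\in[\ell^{-2},h]$. The sequence $\OO a$ is supported on $h\mid j^2n$. From \eqref{eq:Abound} and the Hecke relations we have, for bounded $\sigma$,
\begin{equation}\label{eq:Obound}
\OO A_u(j,n)\ll\ell^\epsilon\,\mathfrak d^\sigma\tau(jn)^C(j^2n)^{-1/2-\sigma}.
\end{equation}
In particular, if $\phi\in\FF_A(x)$ and $N_x\le Q^4$, then
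\begin{equation}\label{eq:Onorm}
\|\OO a_\phi\|^2\ll(\ell h)^\epsilon h^{-1}\LL^C.
\end{equation}

\begin{lem}\label{lem:new}
There are coefficients $\gamma(\ell,\OO,\mm)\ll\ell^\epsilon$ such that
$$q^2\mathcal N(q;a,b)=\sum_{\ell m=q}\ \sum_{h|\ell^\infty}\ \sum_{\OO\text{ of type }(\ell,h)}\ \sum_{\mm|(\ell,m)}\gamma(\ell,\OO,\mm)\,\mathcal T(m;\OO a,\OO b).$$
The same identity holds with $\langle a,b\rangle_q$ in place of $\mathcal N(q;a,b)$ and $m^2\langle\OO a,\OO b\rangle$ in place of $\mathcal T(m;\OO a,\OO b)$.
\end{lem}

\begin{proof}
Fix a newform $f$ of level $q_f$ and a prime $p$. Put $\nu_0=v_p(q_f)$ and $V(\nu)=V_p(\pi_f,\nu)$. For sequences $\alpha,\beta$ supported on powers of $p$, let $\mathfrak D_\nu(\alpha,\beta)=\sum_c\alpha(c)\overline{\beta(c)}$, where $c$ runs over an orthonormal basis of $V(\nu)$. As in the definition of $a(c)$, only $j=1$ is kept when $\nu\ge1$. Then $I(q)\mathcal P(q)$ is the sum over all newforms $f$ of $h_\kappa I(q_f)\|f\|^{-2}\bigotimes_p\mathfrak D_{v_p(q)}$.

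Write $\mathfrak D\circ\mathsf U$ for the form with $\mathsf U$ applied to both arguments. We claim that
\begin{equation}\label{eq:local}
1_{\nu=\nu_0}\mathfrak D_\nu=\mathfrak D_\nu-\mathfrak D_{\nu-1}\circ\mathsf U-\begin{cases}\sum_{r\ge0}(\mathfrak D_{\nu-1}-\mathfrak D_{\nu-2})\circ\mathsf V_r&\text{if }\nu\ge2,\\(1-p^{-2})\sum_{r\ge0}\mathfrak D_0\circ\mathsf V'_r&\text{if }\nu=1.\end{cases}
\end{equation}
This is trivial for $\nu\le\nu_0$, so let $\nu>\nu_0$. The shift $c\mapsto p^{1/2}c(\cdot-1)$ maps $V(\nu-1)$ isometrically onto a hyperplane of $V(\nu)$. This hyperplane contributes $\mathfrak D_{\nu-1}\circ\mathsf U$ to $\mathfrak D_\nu$. It remains to find its normal vector.

The generating series of the elements of $V(\nu)$ are the polynomials of degree at most $\nu-\nu_0$, divided by $1-\lambda_f(p)X+\chi(p)X^2$. If $\nu\ge2$, this denominator has degree at most $\nu-\nu_0$. So the unit normal is $\mathfrak n_p^{1/2}1_{m=0}$, and it contributes $\mathfrak n_p\alpha(1,1)\beta(1,1)$. On the other hand, for every $\nu'\ge0$,
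$$\sum_r(\mathfrak D_{\nu'}\circ\mathsf V_r)(\alpha,\beta)=\mathfrak n_p\alpha(1,1)\beta(1,1)\dim V(\nu').$$
This proves the first case. If $\nu=1$, then $\nu_0=0$. By the Hecke relations, a normal vector is $c(m)=\lambda_f(p^m)-\frac p{p+1}\lambda_f(p)\lambda_f(p^{m-1})$, and
$$\|c\|^2=1-\frac{p|\lambda_f(p)|^2}{(p+1)^2}=\frac1{(1-p^{-2})\mathfrak n_p}.$$
Since $\sum_r(\mathfrak D_0\circ\mathsf V_r')(\alpha,\beta)=\mathfrak n_p\alpha(c)\overline{\beta(c)}$, the second case follows.

The tensor product of \eqref{eq:local} over $p\mid q$ expresses $I(q)\mathcal N(q)$ through the forms $I(q')\mathcal P(q')$ with $q'\mid q$. M\"obius inversion of \eqref{eq:defT} gives
$$q'^2\mathcal P(q';a,b)=\sum_{d|q'}\mu(d)\mathcal T(q'/d;da^{(d)},db^{(d)}).$$
No prime receives two operators, because $\mathsf{DU}=\mathsf{DV}_r=0$ and $\mathsf V'_r$ occurs only when $p\nmid q'$. The coefficient of $\mathcal T(m;\OO a,\OO b)$ in $q^2\mathcal N(q;a,b)$ is thus a product of bounded factors over $p\mid\ell$. Each factor depends on $m$ only through whether $p\mid m$. This gives the first identity.

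Now replace $\mathcal T(m)$ by $m^2\langle\ ,\ \rangle$. This replaces $\mathcal P(q';a,b)$ by $\sum_{(j,q')=1}\sum_na(j,n)b(j,n)$. So we must evaluate the right side of \eqref{eq:local} with $\mathfrak D_\nu$ replaced by $I(p^\nu)\sum_{(j,p^\nu)=1}\sum_n\alpha(j,n)\beta(j,n)$. The result is a form $\sum_mr_m\alpha(1,p^m)\beta(1,p^m)$. For $\nu\ge2$ we read off
$$r_0=I(p^\nu)-\frac{I(p^{\nu-1})-I(p^{\nu-2})}{1-1/p},\qquad r_m=I(p^\nu)-pI(p^{\nu-1})\quad(m\ge1).$$

For $\nu=1$, note that $\langle\ ,\ \rangle$ is the Haar inner product of characters of $U(2)$. By the Hecke relations, the density $(1-p^{-2})\sum_rp^{-r}|\lambda(p^r)|^2$ integrates $|\lambda(p^m)|^2$ to $(1+\frac1p)\sum_{0\le i\le m}p^{-i}$. It integrates $\lambda(p^m)\overline{\omega(p)\lambda(p^{m-2})}$ to $(1+\frac1p)\sum_{0<i<m}p^{-i}$. For $m\ge1$ the bracket in the definition of $\mathsf V_r'$ equals $(\lambda(p^m)-p\,\omega(p)\lambda(p^{m-2}))/(p+1)$. Summing the geometric series, we find
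$$r_0=p^2-1-\Big(1+\frac1p\Big),\qquad r_m=p^2-1-p-\Big(1-\frac{p^2-1}{p^{m+1}}\Big)\quad(m\ge1).$$
In every case $r_m=I(p^\nu)\rho_{p,\nu}(m)$, as required.
\end{proof}

\subsection{Lattice points and Dirichlet $L$-functions}

\begin{lem}\label{lem:lattice}
Let $d\le3$, and let $\Lambda\subset\R^d$ be a lattice with no non-zero vector shorter than $\sv$. For any Schwartz function $\Xi$ and any $z_0\in\R^d$,
$$\sum_{z\in\Lambda+z_0}\Xi\Big(\frac zQ\Big)=\frac{Q^d}{\operatorname{covol}\Lambda}\int\Xi+O\bigg(\Big(1+\frac Q\sv\Big)^{d-1}\sum_{|j|\le d}\|\partial^j\Xi\|_1\bigg).$$
\end{lem}

\begin{proof}
Choose a reduced basis $b_1,\dots,b_d$, so that $\prod|b_i|\asymp\operatorname{covol}\Lambda$. Put $\psi(t)=\Xi((z_0+\sum t_ib_i)/Q)$. By Euler's summation formula in each variable, the error is at most $\sum_{J\ne\emptyset}\|\prod_{i\in J}\partial_i\,\psi\|_1$. The term $J$ is $\ll\prod_{i\notin J}(Q/|b_i|)\sum_j\|\partial^j\Xi\|_1$.
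\end{proof}

\begin{lem}\label{lem:dirichlet}
For $K\ge1$ and $0\le r\le6$ we have
$$\int_{\cc(\chi)\le K}|L(\half,\chi)|^{2r}d\chi\ll K^{2+\max(0,r-4)/3+\epsilon}.$$
\end{lem}

\begin{proof}
The eighth moment over conductors up to $K_1$ and $|t|\le T$ is $\ll(K_1T)^{2+\epsilon}$, by the large sieve \cite[Section 3]{CLMR8}. A dyadic decomposition and H\"older's inequality give the cases $r\le4$. For $r>4$ we use in addition the bound $L(\half,\chi)\ll\cc(\chi)^{1/6+\epsilon}$ of Petrow and Young \cite{PY}.
\end{proof}

\section{First step toward the proofs of Propositions \ref{prop:upper} and \ref{prop:asymp}}\label{sec:first}

Let $a$ be real and finitely supported, and let $W$ be a test function. Write each non-zero row vector $v\in\Z^2$ as $v=j(0,1)\gamma_v$, with $j\ge1$ and $\gamma_v\in\mathbf n(\Z)\backslash\Gamma$. For $g\in G$ and a column vector $\alpha\in\R^2/\Z^2$, define
$$F(g,\alpha)=\sum_{v\ne0}F_v(g)\e(v\alpha),\qquad F_v(g)=\sum_n\frac{a(j,n)}{\sqrt n}W\big(j\,\mathbf a(n)\gamma_vg\big).$$
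Then $F(\gamma g,\gamma\alpha)=F(g,\alpha)$ for $\gamma\in\Gamma$. So $F$ is a smooth, compactly supported function on the space of affine lattices $\mathbb X=\Gamma\backslash(G\times\R^2/\Z^2)$. Let $F'$ be built in the same way from $b$ and $W'$. Parseval's identity and unfolding give
\begin{equation}\label{eq:parseval}
\int_{\mathbb X}F\overline{F'}\,d\alpha\,dg=\langle a,b\rangle\langle W,W'\rangle.
\end{equation}
The bottom row of $j\,\mathbf a(n)\gamma_vg$ is $vg$. Therefore replacing $\alpha$ by $\alpha+g\beta$ has the same effect as replacing $W$ by $W_\beta$.

We sample $F\overline{F'}$ at the torsion points, and put
$$T_q(a,W;b,W')=\int_{\Gamma\backslash G}\ \sum_{\alpha\in q^{-1}\Z^2/\Z^2}F\overline{F'}(g,\alpha)\,dg.$$

\begin{lem}\label{lem:spectral}
We have
$$T_q(a,W;b,W')=\sum_{d|q}\frac{q^2}{I(q/d)}\int_{q_\pi|\frac qd}\ \sum_{c\in\mathcal B(\pi,q/d)}\overline{a^{(d)}(c)}\,b^{(d)}(c)\,\langle W^\pi,W'^\pi\rangle\,d\pi.$$
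\end{lem}

\begin{proof}
The sum over $\alpha$ equals $q^2\sum_{v_0\bmod q}P_{v_0}\overline{P'_{v_0}}$, where $P_{v_0}=\sum_{v\equiv v_0}F_v$. The orbits of $\Gamma$ on $(\Z/q\Z)^2$ are represented by the vectors $(0,d)$ with $d\mid q$, and the stabilizer of $(0,d)$ is $\Gamma_1(q/d)$. Hence
\begin{equation}\label{eq:orbits}
T_q=q^2\sum_{d|q}\int_{\Gamma_1(q/d)\backslash G}P_{(0,d)}\overline{P'_{(0,d)}}\,dg.
\end{equation}
After the substitution $g\mapsto g/d$, the term $d$ becomes the term $1$ for the level $q/d$ and the sequences $a^{(d)},b^{(d)}$. So we may take $d=1$.

The condition $v\equiv(0,1)$ means that $(j,q)=1$ and that $\gamma_v$ has bottom row $(0,\bar j)$ modulo $q$. We unfold $P_{(0,1)}$ against the automorphic form attached to $(c,\xi)$. The nebentypus and the central character at infinity together give the factor $\omega_\pi(j)$. The integral over $\theta$ selects the $n$-th Fourier coefficient. The inner product is therefore
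$$\sum_{(j,q)=1}\sum_na(j,n)\omega_\pi(j)\frac{c(n)}n\int_{\mathbf n(\R)\backslash G}(\xi\overline W)(\mathbf a(n)g)\,dg=a(c)\langle\xi,W^\pi\rangle.$$
The same unfolding shows that $P_{(0,1)}$ is orthogonal to the functions of $\det g$. The spectral theorem now gives the Lemma.
\end{proof}

To average over $q$, we attach to $(g,\alpha)$ and an integer $\mm\ge1$ the lattice
$$\Lambda_\mm(g,\alpha)=\big\{(q,\,g^{-1}(q\alpha-r)):q\in\mm\Z,\ r\in\Z^2\big\}\subset\R^3.$$
It has covolume $\mm/\det g$, and it depends only on the point of $\mathbb X$. For a Schwartz function $\Xi$ on $\R^3$, put
$$\mathcal J_\mm(\Xi)=\int_{\mathbb X}F\overline{F'}(g,\alpha)\sum_{z\in\Lambda_\mm(g,\alpha)}\Xi\Big(\frac zQ\Big)\frac{d\alpha\,dg}{\det g}.$$
The substitution $\alpha=r/q+g\beta$ shows that the vectors with first coordinate $q\ge1$ contribute
\begin{equation}\label{eq:layer}
\int_{\R^2}\Xi\Big(\frac qQ,\frac{q\beta}Q\Big)T_q(a,W_\beta;b,W'_\beta)\,d\beta.
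\end{equation}

We shall evaluate $\mathcal J_\mm(\Xi)$ by Lemma \ref{lem:lattice}. For this we need to control $F$ where the lattice has a short vector. Let $\sv(g,\alpha)$ and $\sv_0(g)$ be the lengths of the shortest non-zero vectors of $\Lambda_1(g,\alpha)$ and of $g^{-1}\Z^2$. Define
$$H_q(\pi;a)=\sum_{d|q/q_\pi}d^2\sum_{c\in\mathcal B(\pi,q/d)}|a^{(d)}(c)|^2$$
and
$$\mathcal C(a;K)=\sum_{q\le K}\int_{\substack{\pi\text{ cuspidal}\\q_\pi|q}}H_q(\pi;a)\Big(1+\frac{q\cc_\infty(\pi)}K\Big)^{-1000}d\pi,\qquad\mathcal D(a;K)=\int_{\sv_0\le K}|F|^2\frac{d\alpha\,dg}{\det g}.$$
Let $\mathcal E(a;K)$ be defined like $\mathcal C(a;K)$, with $\pi$ Eisenstein.

If $\sv\le K$, then either $\sv_0\le K$, or $\Lambda_1$ has a vector of length at most $K$ with first coordinate $1\le q\le K$. So \eqref{eq:layer}, Lemma \ref{lem:spectral} and Lemma \ref{lem:arch}(a) give, for $R$-bounded $W$,
\begin{equation}\label{eq:major}
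\int_{\sv\le K}|F|^2\frac{d\alpha\,dg}{\det g}\ll R^C\big(\mathcal C(a;K)+\mathcal E(a;K)\big)+\mathcal D(a;K).
\end{equation}
Finally we express $H_q$ through $L$-functions.

\begin{lem}\label{lem:H}
Let $a=\OO a_\phi$ with $\OO$ of type $(\ell,h)$, and let $q=sq_\pi$. Then
$$H_q(\pi;a)\ll s^\epsilon\sum_{dr|s}\bigg|\int_{(2)}\Delta(u)\tilde\phi(u)E_{d,r}(u)\prod_iL(\half+u_i,\pi)\,du\bigg|^2.$$
Here $E_{d,r}$ is holomorphic for $-\frac14\le\tRe u_i\le2$, and $E_{d,r}(u)\ll(\ell hs)^\epsilon\mathfrak d^\sigma(d^2r)^{-\sigma}$ with $\sigma=\min_i\tRe u_i$. When $\sigma=0$ we also have $E_{d,r}(u)\ll(\ell hs)^\epsilon h^{-1/4}s^{1/2}$.
\end{lem}

\begin{proof}
The Gram matrix of the vectors $p^{r/2}\lambda_\pi(p^{m-r})$ in $V_p$ is a Toeplitz matrix with symbol $|L_p(\half+it,\pi)|^2/\mathfrak n_p$. Its eigenvalues are therefore bounded below by an absolute constant. Hence
$$H_q(\pi;a)\ll s^\epsilon\sum_{dr|s}d^2r\bigg|\sum_{(j,q/d)=1}\sum_na(dj,rn)\omega_\pi(j)\lambda_\pi(n)\bigg|^2.$$
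Insert the definition of $a_\phi$, and use \eqref{eq:cauchy} at the primes not dividing $\ell s$. This gives the stated formula with
$$E_{d,r}(u)=d\sqrt r\prod_{p|\ell s}\prod_iL_p(\half+u_i,\pi)^{-1}\sum_{\substack{j,n|(\ell s)^\infty\\(j,q/d)=1}}\OO A_u(dj,rn)\omega_\pi(j)\lambda_\pi(n).$$
The first bound follows from \eqref{eq:Obound}, since $7/64<1/4$. For the second, insert the factor $(d^2j^2rn/h)^{1/4}$, which is at least $1$ on the support of the sum.
\end{proof}

\section{Bounding $\mathcal C(a;K)$, $\mathcal E(a;K)$ and $\mathcal D(a;K)$}\label{sec:bounds}

In this section $R\ge2$, the function $W$ is $R$-bounded, and $a=\OO a_\phi$, where $\phi\in\FF_{A+7}(x)$ and $\OO$ has type $(\ell,h)$ with $\ell h\le R$. We may assume that all $x_i\ge0$.

For cuspidal $\pi$, and for $K=1,2,4,\dots$, put
$$S^*_A(\pi;y)=\sup_{\phi\in\FF_A(y)}|S(\pi;\phi)|,\qquad\mathcal S_A(y,K)=\frac1{K^3}\int_{\substack{\pi\text{ cuspidal}\\K/2<\cc(\pi)\le K}}S_A^*(\pi;y)^2\,d\pi.$$
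Trivially $S_A^*(\pi;y)\ll N_y$. By \eqref{eq:Smellin} and H\"older's inequality, uniformly in $y$,
\begin{equation}\label{eq:SbyL}
S_A^*(\pi;y)^2\ll\int_{-\infty}^\infty|L(\half+it,\pi)|^{2k}(1+|t|)^{-1000}dt.
\end{equation}
For $K_0>0$ we define a local average of $\mathcal S_A$ around $(x,K_0)$ by
$$Y_A(x,K_0)=1+\sum_{y\in\Z^k}\ \sum_{K'=1,2,4,\dots}e^{-|y-x|_1/4}\Big(\frac{K'}{K_0}\Big)^{1/2}\Big(1+\frac{K'}{K_0}\Big)^{-500}\mathcal S_A(y,K').$$

\begin{lem}\label{lem:C}
For $K\le K_0$ we have $\mathcal C(a;K)\ll R^CK^{5/2}K_0^{1/2}Y_A(x,K_0)$.
\end{lem}

\begin{proof}
In Lemma \ref{lem:H} we have $E_{d,r}\ll R^Cs^{1/2+\epsilon}$ throughout the tube. Move to $\tRe u_i=0$ and apply Lemma \ref{lem:sep} to $\tilde\phi E_{d,r}$. By the Cauchy--Schwarz inequality,
$$H_{sq_\pi}(\pi;a)\ll R^Cs^{3/2}\sum_ye^{-|y-x|_1/4}S_A^*(\pi;y)^2.$$
Now split $\cc(\pi)$ into dyadic ranges $(K'/2,K']$, and use
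$$\sum_{s\ge1}s^{3/2}(1+sK'/K)^{-1000}\ll(K/K')^{5/2}(1+K'/K_0)^{-500}.\qedhere$$
\end{proof}

In the next two Lemmas we write
$$N=N_x,\qquad N_1=\max_ie^{x_i},\qquad N_2=\min(N_1^2,N),$$
and we assume that $K,N\le Q^4$.

\begin{lem}\label{lem:E}
We have
$$\mathcal E(a;K)\ll R^CQ^\epsilon\Big(K^{8/3}+K^{7/3}N_1+\min\big(KN_2,\ K^2N_2^{3/2}N^{-1/2}\big)\Big).$$
\end{lem}

\begin{proof}
Let $\pi=\chi_1\boxplus\chi_2$. The weight in $\mathcal E(a;K)$ is $(1+s\cc(\chi_1)\cc(\chi_2)/K)^{-1000}$, where $s\le K$. The function $L(\half+u,\pi)$ has a pole at $u=\half-it_j$ whenever $\chi_j(n)=n^{-it_j}$. Outside a set of $\pi$ of measure zero, these poles are simple.

Move all the contours in Lemma \ref{lem:H} to $\tRe u_i=0$. We obtain a sum of terms, indexed by the set of variables in which a residue is taken. Because of the factor $\Delta(u)$, two variables cannot take their residues at the same pole. So at most two residues occur. We write the sum of the residues in one variable as an integral over the boundary of the $\epsilon$-neighbourhood of the poles. On this contour $L(\half+u,\pi)\ll\cc(\pi)^{O(\epsilon)}(1+|u|)$.

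\emph{No residue.} The square of the integral is at most
$$R^CQ^\epsilon\int_{-\infty}^\infty|L(\half+it,\chi_1)L(\half+it,\chi_2)|^{2k}(1+|t|)^{-1000}dt.$$
By Lemma \ref{lem:dirichlet} and a dyadic decomposition of $\cc(\chi_1)$ and $\cc(\chi_2)$, the contribution is $\ll R^CQ^\epsilon\sum_s(K/s)^{8/3}$.

\emph{One residue.} Suppose that the variable is near the pole of $\chi_1$. Then $\tilde\phi$ supplies a factor $O(N_1^{1/2+\epsilon})$ and decays rapidly in $t_1$. At most five variables remain on the critical line. By Lemma \ref{lem:dirichlet} for $\chi_2$, the contribution is $\ll R^CQ^\epsilon N_1\sum_s(K/s)^{7/3}$.

\emph{Two residues}, say in $u_i$ and $u_j$. Now $q_\pi=1$, and there is rapid decay in both $t_1$ and $t_2$. Put $P=e^{x_i+x_j}\le N_2$. The square of the integral is $\ll R^CQ^\epsilon P$. If we first move the other variables to real part $-\frac14$, it is $\ll R^CQ^\epsilon P(N/P)^{-1/2}s$, because $d^2r\le s^2$. Summing either bound over $s\le K$ gives the last term.
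\end{proof}

\begin{lem}\label{lem:D}
We have $\mathcal D(a;K)\ll R^CQ^\epsilon(K^{8/3}+KN_1)$. Moreover $\mathcal D(a;K)=0$ for $K<R^{-2}$.
\end{lem}

\begin{proof}
Integrate over $\alpha$, unfold the sum over $v$, and write $g=j^{-1}\mathbf n(\theta)\mathbf a(y)\mathbf k(w)$. This gives
$$\mathcal D(a;K)=\sum_jj^2\iiint_{\sv_0(g)\le K}\bigg|\sum_na(j,n)\e(n\theta)\frac{W(ny,w)}{\sqrt{ny}}\bigg|^2\frac{d\theta\,dy\,dw}{y^2|w|^4},$$
where $\theta\in\R/\Z$ and $y\le R$. If $\sv_0(g)\le K$, there is $(r_1,r_2)\in\Z^2\setminus0$ with $|r_2|\le RK/j$ and $|r_1-r_2\theta|\le RKy/j$. Put $K_j=R^2K/j$. Then $\theta=r_0/m+\beta y$ with integers $r_0,m$ such that $1\le m\le K_j$ and $|\beta|\le K_j/m$. (If $r_2=0$, then $K_j\ge RKy/j\ge1$, and we can take $m=1$.) The second assertion follows.

Fix $w$, and let $\tilde V_\beta$ be the Mellin transform of $y^{-1/2}W(y,w)\e(\beta y)$. Integration by parts, followed by Plancherel's theorem in $\beta$, gives
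$$\int_{|\beta|\le B}|\tilde V_\beta(it)|^2d\beta\ll R^C(1+|t|/B)^{-1000}\qquad(B\ge1).$$
We have $d\theta\,dy/y^2=d\beta\,dy/y$. So Plancherel's theorem in $y$ yields
$$\mathcal D(a;K)\ll R^C\sum_jj^2\sum_{m\le K_j}\int_{-\infty}^\infty\ \sum_{r_0\bmod m}\bigg|\sum_na(j,n)\e\Big(\frac{nr_0}m\Big)n^{-it}\bigg|^2\Big(1+\frac{m|t|}{K_j}\Big)^{-1000}dt.$$
The sum over $r_0$ equals
$$\sum_{r|m}\frac m{\varphi(m/r)}\sum_{\chi\bmod m/r}\bigg|\sum_na(j,rn)\chi(n)n^{-it}\bigg|^2.$$
Let $\chi^*$ be the Hecke character inducing $\chi(n)n^{-it}$, and let $m$ be $s$ times its conductor. As in Lemma \ref{lem:H},
$$j\sqrt r\sum_na(j,rn)\chi(n)n^{-it}=\int_{(2)}\Delta(u)\tilde\phi(u)E(u)\prod_iL(\half+u_i,\chi^*)\,du,$$
where $E$ is holomorphic and $O(R^CQ^\epsilon)$ for $0\le\tRe u_i\le2$. Move to $\tRe u_i=0$. There is at most one pole, so at most one variable takes a residue. By Lemma \ref{lem:dirichlet}, the terms with no residue contribute $\ll R^CQ^\epsilon\sum_{j,s}(K_j/s)^{8/3}$. A residue occurs only for principal $\chi$, and it decays rapidly in $t$. These terms contribute $\ll R^CQ^\epsilon\sum_j\sum_{m\le K_j}N_1$.
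\end{proof}

\section{Evaluating $\mathcal J_\mm(\Xi)$}\label{sec:J}

Fix a sufficiently small absolute constant $\delta_0>0$. We call a pair $x,x'\in\Z_{\ge0}^k$ \emph{admissible} if
$$x_i+x_j'\le(1+\delta_0)\LL\ \text{ for all }i,j,\qquad|\Sigma x-\Sigma x'|\le\delta_0\LL,\qquad N_x\le Q^3.$$
Write $N=N_x=Q^n$, $\max x_i=\xi\LL$ and $\max x'_j=\xi'\LL$. Up to errors $O(\delta_0)$, we then have $\xi+\xi'\le1$ and $n/6\le\xi,\xi'\le n\le3$. Up to the same errors, it follows that
\begin{equation}\label{eq:exps}
\xi\le1-\frac n6,\qquad\xi\le\frac67,\qquad\min(2\xi,n)\le\frac32,
\end{equation}
and likewise for $\xi'$.

\begin{lem}\label{lem:J}
Let $(x,x')$ be admissible, $\phi\in\FF_{A+7}(x)$ and $\phi'\in\FF_{A+7}(x')$. Let $a=\OO a_\phi$ and $b=\OO a_{\phi'}$, where $\ell h\le R$. Suppose that $W$ and $W'$ are $R$-bounded, and that the derivatives of $\Xi$ of order at most $3$ are $O(R(1+|z|)^{-4})$. Let $0<K_0\le N^{1/3}$ and $Y=Y_A(x,K_0)+Y_A(x',K_0)$. Then
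$$\mathcal J_\mm(\Xi)=\frac{Q^3}\mm\langle a,b\rangle\langle W,W'\rangle\int\Xi+O\bigg(R^CQ^3\Big(\frac{N\|a\|\|b\|}{QK_0^2}+\frac{YK_0}Q+\frac{Y^{1/2}}{Q^{1/200}}\Big)\bigg).$$
\end{lem}

\begin{proof}
Put
$$\mathcal K(g,\alpha)=\frac1{\det g}\sum_{z\in\Lambda_\mm(g,\alpha)}\Xi\Big(\frac zQ\Big)-\frac{Q^3}\mm\int\Xi.$$
By \eqref{eq:parseval}, it suffices to bound $\int_{\mathbb X}|FF'\mathcal K|$. On the support of $F$ we have $1/\det g\ll R^CN$. There are two cases, according to the size of $N$. Sums over $K$ below are dyadic. Only $K\ge R^{-2}$ contribute to them, by Lemma \ref{lem:D} and \eqref{eq:major}.

\subsubsection*{Case 1: $n\le31/20$}
Apply Lemma \ref{lem:lattice} with $d=2$ for each value of the first coordinate $q$, and then with $d=1$ to the sum over $q$. We get
$$\mathcal K\ll R\Big(Q^2+\frac Q{\det g}\Big(1+\frac Q{\sv_0}\Big)\Big).$$
Let $K_1=NQ^{-99/100}\le Q^{14/25}$. By \eqref{eq:parseval} and the Cauchy--Schwarz inequality,
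$$\int_{\mathbb X}|FF'\mathcal K|\ll R^CQ^{3-1/100}\|a\|\|b\|+RQ^3\sum_{K\le K_1}\frac{(\mathcal D(a;K)\mathcal D(b;K))^{1/2}}{KQ}.$$
The first term is acceptable by \eqref{eq:Onorm}. By Lemma \ref{lem:D} and \eqref{eq:exps}, each term of the sum is
$$\ll R^CQ^{\epsilon-1}\big(K_1^{5/3}+Q^{6/7+O(\delta_0)}\big)\ll R^CQ^{-1/15+\epsilon}.$$

\subsubsection*{Case 2: $n>31/20$}
Lemma \ref{lem:lattice} with $d=3$ gives $\mathcal K\ll R(1+Q/\sv)^2/\det g$. As $K_0\le Q$, the region $\sv>K_0$ contributes $O(R^CQ^2NK_0^{-2}\|a\|\|b\|)$. The rest of $\mathbb X$ contributes
$$\ll RQ^3\sum_{K\le K_0}\big(U(K)U'(K)\big)^{1/2},\qquad U(K)=\frac1{K^2Q}\int_{\sv\le K}|F|^2\frac{d\alpha\,dg}{\det g},$$
where $U'$ is defined with $F'$. Since $K^{1/3}\le N^{1/9}\le N_1$, we have $K^{8/3}\le K^{7/3}N_1$. So \eqref{eq:major} and Lemmas \ref{lem:C}--\ref{lem:D} give
$$U(K)\ll R^C\bigg(\frac{Y(KK_0)^{1/2}}Q+Q^{\xi+n/9-1+O(\delta_0)}+Q^{3\xi-n/2-1+O(\delta_0)}\bigg).$$
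The same bound holds for $U'(K)$, with $\xi'$ in place of $\xi$.

The product of the two first terms gives $YK_0/Q$, after we take the square root and sum over $K$. In the other products we bound the first term by $YQ^{n/3-1}$. By \eqref{eq:exps} and $\xi+\xi'\le1$, the exponents of $Q$ are as follows, up to $O(\delta_0)$ and up to exchanging $\xi$ and $\xi'$:
\begin{align*}
\text{first and second terms:}&\quad\xi+\tfrac49n-2\le\tfrac5{18}n-1\le-\tfrac16,\\
\text{first and third terms:}&\quad3\xi-\tfrac16n-2\le1-\tfrac23n\le-\tfrac1{30},\\
\text{both second terms:}&\quad\xi+\xi'+\tfrac29n-2\le-\tfrac13,\\
\text{second and third terms:}&\quad3\xi+\xi'-\tfrac7{18}n-2\le1-\tfrac{13}{18}n\le-\tfrac1{10},\\
\text{both third terms:}&\quad3\xi+3\xi'-n-2\le1-n\le-\tfrac12.
\end{align*}
These products therefore contribute $O(R^CY^{1/2}Q^{3-1/60+O(\delta_0)})$, which is acceptable.
\end{proof}

\section{Proof of Proposition \ref{prop:upper}}\label{sec:upper}

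In this section $k=6$, and all representations are cuspidal. We begin with three Lemmas.

\begin{lem}\label{lem:recursion}
We have $\int_{\cc(\pi)\le Q}d\pi\ll Q^3$. Suppose that all $x_i\le\half(1+\delta_0)\LL$ and that $N_x\le Q^3$. Then for $J\ge1$,
$$\frac1{Q^3}\int_{\cc(\pi)\le Q}S^*_{A+15}(\pi;x)^2d\pi\ll J^2+\frac YJ+Y^{1/2},\qquad Y=Y_A(x,N_x^{1/3}/J).$$
\end{lem}

\begin{proof}
Fix $W=W'\ne0$, and fix a compactly supported $\Xi\ge0$ with $\Xi(z)\ge1$ for $|z|\le C_1+1$. Take $b=a$. By positivity, \eqref{eq:layer}, Lemma \ref{lem:spectral} and Lemma \ref{lem:arch}(b),
$$\int_{\cc(\pi)\le Q}\bigg|\sum_{j,n}a(j,n)\omega_\pi(j)\lambda_\pi(n)\bigg|^2d\pi\ll\mathcal J_1(\Xi).$$
If $a$ is the indicator of $(1,1)$, then $F$ is a fixed function of compact support, and $\mathcal J_1(\Xi)\ll Q^3$. This is the first claim.

Now take $a=a_\phi$ with $\phi\in\FF_{A+7}(x)$. Lemmas \ref{lem:diag} and \ref{lem:J} give the second claim with $|S(\pi;\phi)|$ in place of the supremum, uniformly in $\phi$. To pass to the supremum, let $(\phi_m)$ be an orthonormal basis of the Sobolev space $H_0^{A+15}(x+(-1,1)^6)$, consisting of real test functions. Then $S^*_{A+15}(\pi;x)^2\ll\sum_m|S(\pi;\phi_m)|^2$. The inclusion of this space in $H^{A+11}$ is Hilbert--Schmidt, and $H^{A+11}\subset C^{A+7}$. So $\sum_m\|\phi_m\|^2_{C^{A+7}}\ll1$, and the claim follows.
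\end{proof}

\begin{lem}\label{lem:flip}
For $B\ge1$ put $w_B(z)=\prod_i\min(e^{-Bz_i},e^{z_i/4})$. If $A'$ is large in terms of $A$ and $B$, then
$$\mathcal S_{A'}(x,K)\ll\sum_{y\in\Z^6}w_B\big(x+y-(\log K)\one\big)\,\mathcal S_A(y,K).$$
\end{lem}

\begin{proof}
The functional equation reads $L(\half-u,\pi)=\gamma(u)L(\half+u,\bar\pi)$. For $-\frac14\le\tRe u\le B$ the factor $\gamma$ is holomorphic, and by Stirling's formula
\begin{equation}\label{eq:gamma}
\gamma(u)\ll\cc(\pi)^{\tRe u}(1+|u|)^{2|\tRe u|}.
\end{equation}
Replace $u$ by $-u$ in \eqref{eq:Smellin}, and apply Lemma \ref{lem:sep} to $\tilde\phi(-u)\prod\gamma(u_i)$. Since $S_A^*(\bar\pi;y)=S_A^*(\pi;y)$, we obtain
$$S^*_{A'}(\pi;x)\ll\sum_yw_B\big(x+y-(\log\cc(\pi))\one\big)S_A^*(\pi;y).$$
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

The third Lemma takes the place of an approximate functional equation. It recovers the central value from the antisymmetrized polynomials in which no variable is much longer than $\cc(\pi)^{1/2}$.

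\begin{lem}\label{lem:afe}
Let $0<\delta<1$ and $D=\log\cc(\pi)$. There is $C=C(\delta)$ such that, for every $A$,
$$|L(\half,\pi)|^{12}\ll(1+D)^C\bigg(1+\sum_{0\le x_i\le(\frac12+\delta)D}S_A^*(\pi;x)^2\bigg).$$
\end{lem}

\begin{proof}
By the convexity bound we may assume that $D$ is large. Put
$$\psi(y)=\frac1{2\pi i}\int_{(2)}L(\half+u,\pi)e^{u^2+uy}du=\frac1{2\sqrt\pi}\sum_n\frac{\lambda_\pi(n)}{\sqrt n}e^{-(y-\log n)^2/4}.$$
Then $\int\psi=L(\half,\pi)$. Moving the contour to $\tRe u=\pm2$ gives $\psi^{(j)}(y)\ll\min(e^{2y},e^{2(D-y)})$.

Let $\sigma=50\log D/(\delta D)$, and let $\mathfrak N$ be the $L^2$-norm of $\psi(y)e^{-\sigma y}$. Then $L(\half,\pi)\ll D^C\mathfrak N+1$, so we may assume that $\mathfrak N\ge1$. The $L^1$-norm of $\psi(y)e^{-\sigma y}$ is $O(D^{1/2}\mathfrak N)$. Hence the probability measure
$$\frac1{2\pi\mathfrak N^2}\big|L(\half+\sigma+it,\pi)e^{(\sigma+it)^2}\big|^2dt$$
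has density $O(D)$. With probability at least $\half$, six independent samples from it are therefore $\gg1/D$ apart. By Plancherel's theorem,
\begin{equation}\label{eq:wronski}
\int_{\R^6}\big|\det\big(\psi^{(j-1)}(y_i)\big)_{i,j\le6}\big|^2e^{-2\sigma\Sigma y}dy\gg D^{-30}\mathfrak N^{12}.
\end{equation}

For $j\le5$, Plancherel's theorem and \eqref{eq:gamma} give
$$\int|\psi^{(j)}(y)|^2e^{-2\sigma y}dy\ll D^{10}\mathfrak N^2,\qquad\int|\psi^{(j)}(y)|^2e^{2\sigma y}dy\ll D^{11}e^{2\sigma D}\mathfrak N^2.$$
Here the frequencies $|t|>D$ are negligible because of the Gaussian factor. So the part of \eqref{eq:wronski} in which some $y_i>\half(1+\delta)D$ is $\ll D^{61}e^{-2\sigma\delta D}\mathfrak N^{12}=D^{-39}\mathfrak N^{12}$. The part in which some $y_i<-D$ is smaller still. Thus there is a point $y$, with $-D\le y_i\le\half(1+\delta)D$ for all $i$, at which the determinant is $\gg D^{-C}\mathfrak N^6$ in absolute value.

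This determinant is $S(\pi;\phi)$ for a Gaussian $\phi$ centred at $y$. By a partition of unity it is $\ll\sum_xe^{-c|x-y|_1^2}S_A^*(\pi;x)$. Since $S_A^*(\pi;x)\ll N_x$, the terms with some $x_i>(\half+\delta)D$ contribute $O(1)$.
\end{proof}

\subsection*{Proof of part (a)}
Put
$$M^*(K)=1+\sup_{1\le K'\le K}\frac1{K'^3}\int_{\cc(\pi)\le K'}|L(\half,\pi)|^{12}d\pi.$$
By the convexity bound and Lemma \ref{lem:recursion}, $M^*(K)\ll K^4$. Twisting by $|\det|^{it}$ preserves $d\pi$ and multiplies $\cc(\pi)$ by at most $(1+|t|)^2$. So \eqref{eq:SbyL} gives
\begin{equation}\label{eq:SbyM}
\mathcal S_A(y,K')\ll\int_{-\infty}^\infty M^*\big(K'(1+|t|)^2\big)(1+|t|)^{-994}dt.
\end{equation}
It follows that $Y_A(x,K_0)\ll M^*(Q^{1.01})$ for all $x$ and all $K_0\le Q$. Indeed, if $X=K'(1+|t|)^2$ exceeds $Q^{1.01}$, then $M^*(X)\ll(X/Q)^{404}$, and such terms contribute $O(1)$.

Let $K$ be a large power of $2$, and suppose that all $y_i\le\half(1+\delta_0)\log K$. Apply Lemma \ref{lem:recursion} to $y$, with $Q=\max(K,N_y^{1/3})\le K^{1+\delta_0}$ and $J=M^*(Q^{1.01})^{1/3}$. This gives
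\begin{equation}\label{eq:step}
\mathcal S_{A+15}(y,K)\ll\Big(1+\frac{N_y}{K^3}\Big)M^*(K^{1.1})^{2/3}.
\end{equation}

Let $\delta=\delta_0/12$. We claim that, for large $A'$,
\begin{equation}\label{eq:step2}
\mathcal S_{A'}(x,K)\ll M^*(K^{1.1})^{2/3}\qquad\text{if all }x_i\le(\half+\delta)\log K.
\end{equation}
If $N_x\le K^3$, this is \eqref{eq:step}. Otherwise all $x_i\ge(\half-5\delta)\log K$, and we use Lemma \ref{lem:flip}. With $z=x+y-(\log K)\one$ we have $N_y/K^3\le e^{\Sigma z}$. If all $z_i\le\delta\log K$, then \eqref{eq:step} applies to $y$, and the factor $1+e^{\Sigma z}$ is absorbed by $w_B(z)$. For the other $y$ we use $\mathcal S_A(y,K)\ll N_y^2\le K^6e^{2\Sigma z}$. They contribute $O(1)$ if $B$ is large in terms of $\delta$. This proves \eqref{eq:step2}.

By Lemma \ref{lem:afe} and \eqref{eq:step2}, for all large $K$,
$$\log M^*(K)\le C\log\log K+\tfrac23\log M^*(K^{1.2}).$$
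We iterate this inequality. Since $M^*(K)\ll K^4$ and $\frac23\cdot1.2<1$, the last term tends to zero. We conclude that
\begin{equation}\label{eq:logbound}
M^*(K)\ll(\log2K)^C.
\end{equation}
By H\"older's inequality and Lemma \ref{lem:recursion}, the same bound holds for the lower moments. Part (a) follows on restricting to the representations $\pi_f\otimes|\det|^{it}$, which have conductor $O(q(1+|t|)^2)$. We also record that, for every $k\le6$ and all $y$,
\begin{equation}\label{eq:Ybound}
\mathcal S_A(y,K)\ll(\log2K)^C,\qquad Y_A(y,K_0)\ll(\log(2+K_0))^C.
\end{equation}

\subsection*{Proof of part (b)}
Call $x$ \emph{$B$-central} for $K$ if $|x-\half(\log K)\one|_1\le B\log\log K$. Call $\vartheta>0$ \emph{good} if for every $B$ there is an $A$ such that $\mathcal S_A(x,K)\ll(\log K)^\vartheta$ for all large $K$ and all $B$-central $x$. By \eqref{eq:Ybound}, some $\vartheta$ is good. We show that if $\vartheta$ is good, then so is $2\vartheta/3$.

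Let $y$ be $B$-central for $K$. Put $J=(\log K)^{\vartheta/3}$ and $K_0=N_y^{1/3}/J=K(\log K)^{O(1)}$. Consider the terms $(y',K')$ of $Y_A(y,K_0)$. Those for which $|y'-y|_1+|\log(K'/K_0)|$ exceeds a large multiple of $\log\log K$ contribute $O(1)$, by \eqref{eq:Ybound}. In the other terms $y'$ is $B'$-central for $K'$, with $B'$ fixed. Hence $Y_A(y,K_0)\ll(\log K)^\vartheta$ for large $A$. Lemma \ref{lem:recursion}, with $Q=\max(K,N_y^{1/3})$, now gives
$$\mathcal S_{A+15}(y,K)\ll\Big(1+\frac{N_y}{K^3}\Big)(\log K)^{2\vartheta/3}.$$
This holds for every fixed $B$. If $x$ is central and $N_x>K^3$, we remove the first factor by Lemma \ref{lem:flip}, as in the proof of \eqref{eq:step2}. This time we use \eqref{eq:Ybound} for the terms in which $|z|_1$ exceeds a large multiple of $\log\log K$. Thus $2\vartheta/3$ is good.

After finitely many steps we find that $\epsilon$ is good. Multiplication by $e^{it\Sigma y}$ commutes with $\Delta(\partial_y)$, so $S_A^*(\pi_f;x)\ll S^*_A(\pi_f\otimes|\det|^{it};x)$ for $|t|\le1$. Integrating over these $t$ gives part (b). \qed

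\section{Proof of Proposition \ref{prop:asymp}}\label{sec:asymp}

We may assume that $x$ and $x'$ have non-negative entries. Put $\Psi_1(s)=\Psi(s)/s^2$. By Lemma \ref{lem:new}, the left side of \eqref{eq:offdiag} equals
\begin{equation}\label{eq:sieved}
\frac1{Q^2}\sum_{\ell}\sum_{h|\ell^\infty}\sum_\OO\sum_{\mm|\ell}\gamma(\ell,\OO,\mm)\sum_{\mm|m}\Psi_1\Big(\frac{\ell m}Q\Big)\Big(\mathcal T(m;a,b)-m^2\langle a,b\rangle\Big),
\end{equation}
where $a=\OO a_\phi$ and $b=\OO a_{\phi'}$.

\subsection*{The terms with $\ell h>R$}
By Lemma \ref{lem:H} with $\sigma=0$,
$$\mathcal T(m;a,a)\ll\sum_{qs=m}q^2\sumh_{f\in\mathcal H(q)}H_m(\pi_f;a)\ll\frac{(\ell h)^\epsilon}{h^{1/2}}\sum_{qs=m}s^{1+\epsilon}q^2\sumh_{f\in\mathcal H(q)}\int\frac{|L(\half+it,f)|^{2k}}{(1+|t|)^7}dt.$$
By Proposition \ref{prop:upper}(a), the sum of this over $m\le2Q/\ell$ is $\ll(\ell h)^\epsilon h^{-1/2}(Q/\ell)^3\LL^C$. The same bound holds for $b$, and hence for $|\mathcal T(m;a,b)|$. By \eqref{eq:Onorm} it also holds for $m^2|\langle a,b\rangle|$. So these terms contribute to \eqref{eq:sieved} at most
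$$Q\LL^C\sum_\ell\sum_{h|\ell^\infty}\frac{(\ell h)^\epsilon}{\ell^3h^{1/2}}\Big(\frac{\ell h}R\Big)^{1/4}\ll Q\LL^CR^{-1/4}.$$

\subsection*{The terms with $\ell h\le R$}
The sum of $|\gamma(\ell,\OO,\mm)|$ over these terms is $O(R^2)$. With $Q_1=Q/\ell$, it is therefore enough to prove that
\begin{equation}\label{eq:goal}
\sum_{\mm|m}\Psi_1\Big(\frac m{Q_1}\Big)\Big(\mathcal T(m;a,b)-m^2\langle a,b\rangle\Big)\ll Q^3\LL^CR^{-3}.
\end{equation}
If $c_0$ is small, the pair $(x,x')$ is admissible with $Q_1$ in place of $Q$.

We first choose test functions that nearly isolate the holomorphic forms of weight $\kappa$. Let $R_1=R^{C_2}$, where $C_2$ is a large constant. Let $V$ be a smooth function equal to $1$ on $[1/R_1,R_1]$ and supported in $[1/(2R_1),2R_1]$, with $y^jV^{(j)}(y)\ll1$. Fix a real smooth $U$ supported in $[-1,1]$ with $\int U=1$. Put
$$W(y,w)=y^{\kappa/2}e^{-2\pi y}V(y)\Big(\frac{iw_1+w_2}{|w|}\Big)^{-\kappa}U\big(\log(y|w|^2)\big).$$
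Define $W'$ in the same way, with $U$ replaced by a function $U'$ that equals $1$ on $[-T,T]$ and is supported in $[-T-1,T+1]$. Since $|\Sigma x-\Sigma x'|\le\log R$, we can choose $T=\log R+O(1)$, $T\ge1$, so that
\begin{equation}\label{eq:UU}
\int U(s+\log j^2n)\,U'(s+\log j'^2n')\,ds=1\qquad\text{whenever }a(j,n)b(j',n')\ne0.
\end{equation}
Both $W$ and $W'$ are $R_1^C$-bounded. For $j=1,2$ let
$$I_j=\int_0^\infty y^{\kappa-2}e^{-4\pi y}V(y)^jdy=h_\kappa\big(1+O(R_1^{-1})\big).$$
Then $\langle W,W'\rangle=\pi I_2$.

Consider first the part of $T_m(a,W;b,W')$ in which $\pi_\infty$ is a twist of the discrete series of weight $\kappa$. We compute it from \eqref{eq:orbits}, writing $dg=\half\,ds\,d\theta\,dy\,d(\arg w)/y^2$ with $s=\log\det g$. Let $f\in S_\kappa(\Gamma_1(m))$ have nebentypus $\chi$. On a slice where $s$ is fixed, the lift $y^{\kappa/2}f(\theta+iy)((iw_1+w_2)/|w|)^{-\kappa}$ has squared norm $2\pi\|f\|^2$. By unfolding, its inner product with $P_{(0,1)}$ is
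$$2\pi I_1\sum_{j,n}a(j,n)\chi(j)\lambda_f(n)U(s+\log j^2n).$$
The terms with $d>1$ are treated in the same way. By \eqref{eq:UU}, this part of $T_m$ is exactly $\pi I_1^2h_\kappa^{-1}\mathcal T(m;a,b)$.

Next consider any other $\pi$. Without the factor $V$, the function $W$ would be an eigenfunction of $\Omega_0=\Omega-Z^2/4$ with eigenvalue $\kappa(2-\kappa)/4$. As $\kappa\ge3$, the eigenvalue of $\Omega_0$ on $\pi_\infty$ differs from this by at least $3/4$. The functions $Z^i\Omega_0^j(\Omega_0-\kappa(2-\kappa)/4)W$ are supported on $y\asymp1/R_1$, where they are $O(R_1^{-\kappa/2})$, and on $y\asymp R_1$, where they are exponentially small. By \eqref{eq:Wpi},
$$\|W^\pi\|\le\int\Big(\int|W(y,w)|^2\frac{dy}{y^3}\Big)^{1/2}\frac{dw}{|w|^2}$$
for any test function $W$. Applying this to the functions just described, and to $W'$, we find
$$\|W^\pi\|\ll R_1^{-1/2}\cc_\infty(\pi)^{-1000},\qquad\|W'^\pi\|\ll\log R.$$
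By Lemma \ref{lem:spectral}, these $\pi$ contribute to $\sum_{m\le2Q_1}|T_m|$ an amount
$$\ll R_1^{-1/2}(\log R)\Big(\big(\mathcal C(a;2Q_1)\mathcal C(b;2Q_1)\big)^{1/2}+\big(\mathcal E(a;2Q_1)\mathcal E(b;2Q_1)\big)^{1/2}\Big).$$
The cuspidal term is $O(R^CQ^3\LL^C)$, by Lemma \ref{lem:C} and \eqref{eq:Ybound}. By Lemma \ref{lem:E} and \eqref{eq:exps}, the square of the Eisenstein term is
$$\ll R^CQ^\epsilon\big(Q^{8/3}+Q^{7/3+\xi}\big)\big(Q^{8/3}+Q^{7/3+\xi'}\big)\ll R^CQ^6,$$
because $\xi,\xi'\le6/7$ and $\xi+\xi'\le1$, up to $O(\delta_0)$. The constants $C$ here do not depend on $C_2$. So, if $C_2$ is large,
\begin{equation}\label{eq:holo}
\sum_{\mm|m}\Psi_1\Big(\frac m{Q_1}\Big)T_m(a,W;b,W')=\frac{\pi I_1^2}{h_\kappa}\sum_{\mm|m}\Psi_1\Big(\frac m{Q_1}\Big)\mathcal T(m;a,b)+O(Q^3\LL^CR^{-3}).
\end{equation}

It remains to evaluate the left side. As a function of $\beta$, the product $F\overline{F'}(g,\alpha+g\beta)$ is a trigonometric polynomial whose frequencies $(v-v')g$ have length at most $R_1^C$. Let $\Theta$ be a dilate of a fixed Schwartz function on $\R^2$, with Fourier transform equal to $1$ on that ball. Then
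$$\int_{\R^2}\Theta(\beta)T_m(a,W_\beta;b,W'_\beta)\,d\beta=T_m(a,W;b,W').$$
By \eqref{eq:layer}, the left side of \eqref{eq:holo} is $\mathcal J_\mm(\Xi)$, with $Q_1$ in place of $Q$ and with $\Xi(s,\beta)=\Psi_1(s)\Theta(\beta/s)$.

We apply Lemma \ref{lem:J} with $K_0=N_x^{1/3}$, and with a power of $R_1$ in place of $R$. By \eqref{eq:Onorm} and \eqref{eq:Ybound},
$$\mathcal J_\mm(\Xi)=\pi I_2\langle a,b\rangle\frac{Q_1^3}\mm\int s^2\Psi_1(s)\,ds+O\bigg(R_1^CQ^3\LL^C\Big(\Big(\frac{N_x}{Q^3}\Big)^{1/3}+Q^{-1/200}\Big)\bigg).$$
The error term is $O(Q^3\LL^CR^{-3})$ if $c_0$ is small in terms of $C_2$. Finally,
$$\frac{Q_1^3}\mm\int s^2\Psi_1(s)\,ds=\sum_{\mm|m}m^2\Psi_1\Big(\frac m{Q_1}\Big)+O(Q^2),\qquad\frac{h_\kappa I_2}{I_1^2}=1+O(R_1^{-1}).$$
Comparing with \eqref{eq:holo} gives \eqref{eq:goal}. This proves Proposition \ref{prop:asymp}, and with it Theorems \ref{thm:precise} and \ref{thm:main}. \qed

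\end{document}
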